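# Self-organization in soliton turbulence is slower than any power law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Statistical theories of soliton turbulence predict that a solution of a focusing nonlinear Schrödinger (NLS) equation in a box relaxes to the ground state, surrounded by fluctuations of vanishing amplitude. Jordan and Josserand proposed that the particle number in the fluctuations decays like $t^{-1/4}$, and that a truncation to $n$ modes equilibrates in a time of order $n^4$. We prove that no power law of this kind holds asymptotically. For power law and saturated nonlinearities, on every sufficiently long circle whose length avoids a countable set, no finite energy solution other than a ground state approaches the ground states at an algebraic rate. The equilibration time of the truncated system exceeds every power of $n$. For the equation that Jordan and Josserand simulated, the result covers all but countably many lengths beyond the threshold of modulational instability. No statistical assumption and no smallness of the energy are needed. The obstruction is a weighted number of Bogoliubov quasiparticles, which we show to be an adiabatic invariant to all orders, uniformly in $n$.

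## I. Introduction: Soliton Turbulence and Its Time Scales

Entropy arguments often identify the large structure that a conservative turbulent system will select, as they do for the vortices of a two-dimensional fluid. They do not say how long the selection takes. We study this question for the NLS equation and its spectral truncations,

$$
i\psi_t+\psi_{xx}+\Pi_n\big(f(|\psi|^2)\psi\big)=0,\qquad \psi=\Pi_n\psi, \tag{1}
$$

on a circle of length $L$. The projection $\Pi_n$ retains the wave numbers $2\pi k/L$ with $|k|\le n$, and $n=\infty$ is the full equation. The Hamiltonian, particle number and momentum,

$$
H=\int\big(|\psi_x|^2-F(|\psi|^2)\big)dx,\qquad N=\int|\psi|^2dx,\qquad P=\operatorname{Im}\int\bar\psi\psi_x\,dx,
$$

are conserved, where $F'=f$ and $F(0)=0$. We take the usual nonlinearities of soliton turbulence,

$$
f(\rho)=\rho^{s/2}\ \ (0<s<4),\qquad f(\rho)=\frac{\rho}{1+\rho},\qquad f(\rho)=1-e^{-\rho}. \tag{2}
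$$

Solutions with data in the Sobolev space $H^1$ are then global, and $H$ and $N$ bound their $H^1$ norm uniformly in $t$ and $n$ [1].

A ground state is a minimizer of $H$ on the sphere $N=N^0$, without truncation. Up to a phase it is a positive solution of

$$
\phi_{xx}+f(\phi^2)\phi-\lambda\phi=0. \tag{3}
$$

Let $d(\psi)$ be the $L^2$ distance from $\psi$ to the set of ground states. Then $d^2$ measures the number of particles in the fluctuations.

Zakharov *et al.* [2] proposed that the ground state is a statistical attractor. In the mean-field theory of Jordan, Turkington and Zirbel [3], the excess energy is shared equally among the modes, and $d^2=O(1/n)$ in equilibrium. Jordan and Josserand [4] found close agreement with this equilibrium in simulations, and asked how long the system needs to reach it. Guided by their data and by an estimate of Pomeau [5], they proposed that equipartition holds behind a front $k_{\max}(t)\sim t^{1/4}$. This gives the fluctuation spectrum and equilibration time

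$$
\langle|\delta\psi_k|^2\rangle\sim t^{-1/4}k^{-2},\qquad t_n\sim n^4. \tag{4}
$$

The equilibrium picture has since been made rigorous in several ensembles, by Ellis *et al.* [6], Chatterjee [7], and Forlano, Höfer and Tolomeo [8]. Relaxation times have been estimated for stochastic versions of the dynamics [9,10]. For the Hamiltonian flow, polynomial bounds on Sobolev norms [11] give only power law lower bounds on the time needed to move energy to a given scale.

Longer times have been reached by normal forms. Faou, Gauckler and Lubich [12] treated perturbations of plane waves that are small in a high Sobolev norm. The closest results are those of Bernier and Grébert [13] and of Bernier, Grébert and Robert [14]. They show that the low modes of small, rough solutions of NLS with a generic external potential are frozen beyond all polynomial times, with estimates that deteriorate as the wave number grows. These results do not decide (4). Here the background is a large soliton, there is no adjustable potential, and the fluctuations carry energy of order one. The quantity $d^2$ also involves all the modes, including those at the cutoff.

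Our main result is the following, in which $d_n=d+1/n$ and $d_\infty=d$.

*Fix $f$ as in (2) and $N^0>0$. There is a length $L_0$ such that the following holds for all $L>L_0$ outside a countable set. For every $H^0$ and every $\eta>0$ there is $c>0$ such that, for all $1\le n\le\infty$, every $H^1$ solution of (1) with $N=N^0$ and $H\le H^0$ satisfies*

$$
d_n(\psi(t))\ \ge\ c\,\min\big\{d_n(\psi(0)),\ (1+|t|)^{-\eta}\big\}\qquad\text{for all }t. \tag{5}
$$

*For $f(|\psi|^2)=|\psi|$, the main case simulated in [4], one may take $L_0=(2\pi)^{4/3}(N^0)^{-1/3}$. This is the length at which the uniform state becomes modulationally unstable.*

The proof borrows three ideas. The elimination of a Fourier mode by a conservation law is used in [12]. The usefulness of frequencies that accumulate modulo the integers was recognized in [13]. A phonon number dressed by a Lie series was used by Huveneers and Lukkarinen [15] to explain slow relaxation in anharmonic chains, and a related adiabatic freezing was observed for lattice breathers in [16]. What we add is that all resonances of the soliton conserve one positive weighted number of quasiparticles, and that this number can be dressed with no small divisors.

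We first study the ground state and its resonances. We then remove the symmetries, construct the adiabatic invariant, and deduce (5) and its consequences for (4).

## II. The Ground State and Its Resonances

We begin with some facts about the ground state. They are of a standard kind, and we derive them in the form we need.

A minimizer exists by compactness. Its modulus is also a minimizer, so it solves (3) and has no zero, by uniqueness for this ordinary differential equation. The phase is therefore constant. The symmetric decreasing rearrangement is a minimizer with the same maximum and the same multiplier $\lambda=\int(f(\phi^2)\phi^2-\phi_x^2)/N^0$, so it is a translate. We may thus take $\phi$ positive, smooth, even and nonincreasing on $(0,L/2)$. A solution of (3) is symmetric about each critical point, so either $\phi$ is constant or $\phi_x<0$ on $(0,L/2)$.

The quadratic part of $H+\lambda N$ at $\phi+u+iv$ is $(\mathcal L_+u,u)+(\mathcal L_-v,v)$, where

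$$
\mathcal L_-=-\partial_x^2+\lambda-f(\phi^2),\qquad \mathcal L_+=\mathcal L_--2\phi^2f'(\phi^2).
$$

We have $\mathcal L_-\phi=0$, $\mathcal L_+\phi_x=0$ and $\mathcal L_+\le\mathcal L_-$. For $L_0$ we may take any length beyond which the following property holds.

**(G)** *The profile $\phi$ is unique and nonconstant, and $\mathcal L_+$ is positive definite on $X=\{\phi,\phi_x\}^\perp$.*

To see that (G) holds for large $L$, put $g(\rho)=F(\rho)/\rho$. The solitary wave on the line with frequency $\lambda$ has

$$
N=\lambda^{1/2}\int_0^1\frac{d\tau}{g'(g^{-1}(\lambda\tau))\sqrt{1-\tau}}.
$$

For the powers this is a multiple of $\lambda^{2/s-1/2}$, and for the saturated nonlinearities $g$ is concave. In each case $dN/d\lambda>0$. This slope condition implies that the operator $\mathcal L_+$ of the solitary wave is positive on functions orthogonal to the wave and to its derivative [17].

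Let $H_{\mathbb R}<0$ be the infimum of $H$ on the line at $N=N^0$. Compactly supported trial functions give $\limsup H(\phi)\le H_{\mathbb R}$ as $L\to\infty$. The minimizers are bounded in $H^1(-L/2,L/2)$ and obey $\phi(x)^2\le N^0/(2|x|)$. Along a subsequence they therefore converge uniformly to some $\Phi$, and the potential energies converge because $g(\rho)\to0$ as $\rho\to0$. Hence $H(\Phi)\le H_{\mathbb R}$ and $N(\Phi)\le N^0$.

Multiplying $\Phi$ by a constant larger than one lowers its negative energy, so both inequalities are equalities. Thus $\Phi$ is the unique even solitary wave with particle number $N^0$. Convergence of the norms gives $\phi\to\Phi$ and $\phi_x\to\Phi_x$ in $L^2$, and $\lambda$ tends to the frequency $\lambda_*>0$ of $\Phi$. In particular $\phi$ is not constant.

Write $V=f(\Phi^2)+2\Phi^2f'(\Phi^2)$. We claim that

$$
\mathcal L_+\ge c_0>0\quad\text{on }X,\ \text{uniformly for large }L. \tag{6}
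$$

Otherwise a sequence of unit vectors in $X$ has a local weak limit $u\perp\Phi,\Phi_x$ with $\|u\|\le1$ and $\int u_x^2+\lambda_*-\int Vu^2\le0$. Then $u\ne0$, which contradicts positivity on the line.

The same argument gives uniqueness. The difference $u$ of two centered minimizers is even and orthogonal to their average. Subtracting their equations gives $\int(u_x^2+\bar\lambda u^2-\tilde Vu^2)=0$, where $\bar\lambda\to\lambda_*$ and the difference quotient $\tilde V$ tends uniformly to $V$. Hence $u=0$ for large $L$.

For $s=1$ the range of (G) can be found explicitly. Rescaling to $L=2\pi$ replaces $N^0$ by $N^0(L/2\pi)^3$. If this exceeds $2\pi$, the constant is not a minimizer, because its $\mathcal L_+$ is negative on $\cos x$. The solutions of $\phi_{xx}=\lambda\phi-\phi^2$ with $\lambda>0$, least period $2\pi$ and maximum at $0$ are $\lambda/2-6\wp(x+i\tau)$, where $\wp$ has periods $2\pi$ and $2i\tau$. Let $\mu$ be the mean of $\phi$, and let $b=\lambda\phi^2-\frac23\phi^3-\phi_x^2$ be the first integral. In terms of the Eisenstein series at $q=e^{-2\tau}\in(0,1)$,

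$$
\lambda^2=E_4,\qquad 2\mu=\lambda+E_2,\qquad 6b=\lambda^3+E_6.
$$

Let a prime denote $q\,d/dq$. Ramanujan's identities $12E_2'=E_2^2-E_4$ and $3E_4'=E_2E_4-E_6$ [18] give $\mu'=(\lambda\mu^2-3b)/(6\lambda)$.

Write an overline for the spatial mean. The equation gives $\overline{\phi^2}=\lambda\mu$, so $\mu<\lambda$. It also gives $\overline{\phi_x^2/\phi^2}=\overline{\phi_{xx}/\phi}=\lambda-\mu$, whence $3b\,\overline{\phi^{-2}}=\mu$. By Jensen's inequality $3b\le\mu^3$, so $\mu'>0$. Also $\lambda'>0$, since $E_4$ has positive coefficients. Thus $N=2\pi\lambda\mu$ has $N'>0$, and the minimizer is unique.

It remains to check positivity for $s=1$. On odd functions it holds because $\phi_x$ is the lowest odd eigenfunction. On $\phi^\perp$ we have $\mathcal L_+\ge0$ by minimality. An even null vector $u$ of this constrained form satisfies $\mathcal L_+u=\beta\phi$ for some $\beta$. Since $\mathcal L_+\phi'=-\lambda'\phi$, the function $u_0=u+\beta\phi'/\lambda'$ is in the kernel of $\mathcal L_+$. It is therefore orthogonal to $\phi$ and to $\phi^2=-\mathcal L_+\phi$, both of which lie in the range. If $u_0\ne0$, it is the second even eigenfunction and changes sign at exactly one $x_0\in(0,\pi)$. It then cannot be orthogonal to $\phi(\phi-\phi(x_0))$. Hence $u_0=0$, and $N'\ne0$ forces $\beta=0$ and $u=0$. This proves (G) for the stated $L_0$.

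We return to general $f$. Under (G), the linearization of (3) and of the constraint $N=N^0$, with respect to $\lambda$ and even $\phi$, is injective and of index zero. The minimizer is continuous in $L$ by compactness and uniqueness. After rescaling to a fixed circle, the implicit function theorem shows that $(\phi,\lambda)$ is real analytic in $L\in(L_0,\infty)$.

The normal modes, or Bogoliubov modes, are the solutions of

$$
\mathcal L_+u=\omega v,\qquad \mathcal L_-v=\omega u,\qquad\omega>0. \tag{7}
$$

Adding a multiple of $\phi$ to $v$ and of $\phi_x$ to $u$ identifies (7) with the same problem for the compressions $\Lambda_\pm$ of $\mathcal L_\pm$ to $X$. The numbers $\omega^{-2}$ are thus the eigenvalues of the positive compact operator $\Lambda_+^{-1/2}\Lambda_-^{-1}\Lambda_+^{-1/2}$.

Within each parity class the frequencies are simple. Otherwise some nonzero mode has $u(0)=u_x(0)=0$, and we can normalize $y=-v$ so that $(y,y_x)$ equals $(1,0)$ or $(0,1)$ at $x=0$. With $\xi=-\phi_x>0$ on $(0,L/2)$, equations (7) read

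$$
(\xi u_x-\xi_xu)_x=\omega\xi y,\qquad(\phi y_x-\phi_xy)_x=\omega\phi u.
$$

As long as $y>0$, the first identity shows that $u/\xi$ increases from its limit $0$ at the origin. The second then shows that $y/\phi$ increases. Hence both $y$ and $\phi y_x-\phi_xy$ are positive at $L/2$. But the first vanishes there for odd modes, and the second for even modes, a contradiction. There is no Jordan block either, since the adjoint eigenvector is $(v,u)$ and $\omega\int uv=(\mathcal L_-v,v)>0$.

Label the frequencies by parity and by rank within the parity class, and enumerate these labels once and for all by $j=1,2,\dots$. Each $\omega_j$ is analytic in $L$, by perturbation theory for simple eigenvalues [19]. We adjoin the analytic function

$$
\omega_\infty=\lambda-\frac1L\int\big(f(\phi^2)+\phi^2f'(\phi^2)\big)dx,
$$

which will be the frequency shift of very short waves. It tends to $\lambda_*$ as $L\to\infty$.

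By the min–max principle, a frequency of given parity and rank lies between the corresponding eigenvalues of $\Lambda_+$ and $\Lambda_-$. Using (6) and $\mathcal L_-\le-\partial_x^2+\lambda$, we find that the limit points of each $\omega_j$ as $L\to\infty$ lie in $[c_0,\lambda_*]$.

The eigenvalues of $\Lambda_+$ are also bounded below, up to $o(1)$, by the Neumann eigenvalues of $-\partial_x^2+\lambda_*-V$ on $(-L/2,L/2)$. Since $V$ decays exponentially, a nonzero solution of $y_{xx}+Vy=0$ has finitely many zeros on the line. By Sturm comparison, the number of Neumann eigenvalues below $\lambda_*$ is bounded independently of $L$. Along a suitable sequence $L\to\infty$ we therefore have

$$
\omega_j/\lambda_*\to\kappa_j>0,\qquad\kappa_j=\kappa_\infty=1\ \text{ for all but finitely many }j.
$$

Now let $(l_j)_{1\le j\le\infty}$ be integers, finitely many of them nonzero, with $\sum l_j\kappa_j\ne0$. The analytic function $(L/2\pi)^2\sum l_j\omega_j$ is unbounded on $(L_0,\infty)$. It is thus nonconstant, and takes integer values at only countably many $L$. There are countably many families $(l_j)$. Outside a countable set of lengths, all such integer families consequently obey the selection rule

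$$
\sum_jl_j\omega_j\in\Big(\frac{2\pi}{L}\Big)^2\mathbb Z\quad\Longrightarrow\quad\sum_jl_j\kappa_j=0. \tag{8}
$$

The rule permits resonances, provided they conserve the number of quasiparticles counted with the weights $\kappa_j$. We fix such an $L$ from now on.

## III. Reduced Model of the Fluctuations

Rescale $x$ and $t$ so that $L=2\pi$. This multiplies $f$ and the frequencies by a constant, and the lattice in (8) becomes $\mathbb Z$. Fourier coefficients refer to $e^{ikx}/\sqrt{2\pi}$. We write $\|\cdot\|$ and $|\cdot|_1$ for their $\ell^2$ and $\ell^1$ norms. All constants below are independent of $n$ and of the solution, and $\asymp$ denotes two-sided bounds with such constants. We work where $N=N^0$, $H\le H^0$ and $d_n$ is small, so that $n$ is large or infinite.

Both $\phi_0$ and $\phi_1$ are positive, the latter because $\phi$ decreases on $(0,\pi)$. Let $\theta_0,\theta_1$ be the arguments of $\psi_0,\psi_1$. We remove phase and position by setting

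$$
z_k=\psi_ke^{-i\theta_0-ik(\theta_1-\theta_0)}.
$$

For $k\ne0,1$ and $|k|\le n$ let $w_k=z_k-\phi_k$, and put $w_k=0$ otherwise. Sums involving $w$ run over $k\neq0,1$. Define

$$
Q(w)=\sum k|w_k|^2,\qquad p=P-Q(w).
$$

The conservation laws determine the two remaining amplitudes:

$$
\begin{aligned}
z_1^2&=\phi_1^2+p-2\operatorname{Re}\sum k\phi_kw_k,\\
z_0^2&=\phi_0^2-p-2\operatorname{Re}\sum(1-k)\phi_kw_k-\|w\|^2+\|\phi-\Pi_n\phi\|^2.
\end{aligned} \tag{9}
$$

The field $z$ is unchanged when $\psi$ is translated or multiplied by a phase, so to estimate it we may assume $\|\psi-\phi\|=d$. Then $\theta_0,\theta_1=O(d)$, and the smoothness of $\phi$ gives $d\le\|z-\phi\|\le Cd$. Put $\varepsilon=\|w\|+|p|$. From (9) and the $H^1$ bound,

$$
d_n\asymp\varepsilon+1/n,\qquad |w|_1\le C\|w\|^{1/2}\|w\|_{H^1}^{1/2}\le C\varepsilon^{1/2}. \tag{10}
$$

The second inequality is what permits an expansion when the energy of the fluctuations is not small.

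Let $h$ be $H(z)$, regarded through (9) as a function of $w$ at fixed $N^0$ and $P$. Since $\dot\theta_j=-\partial H/\partial|\psi_j|^2$ for $j=0,1$, the chain rule gives $i\dot w_k=\partial h/\partial\bar w_k$ for $|k|\le n$. The corresponding Poisson bracket is

$$
\{A,B\}=-i\sum\big(\partial_{w_k}A\,\partial_{\bar w_k}B-\partial_{\bar w_k}A\,\partial_{w_k}B\big),\qquad\{p,A\}=-\{Q,A\}.
$$

For $n=\infty$ we have $h=\sum k^2|w_k|^2+G(w,p)$, where, up to a constant,

$$
G=z_1^2+2\operatorname{Re}\sum k^2\phi_kw_k-\int F(|z|^2)dx.
$$

Because $\phi>0$, the function $G$ and its $\ell^2$-valued gradient in $w$ are smooth near $0$ in $\ell^1\times\mathbb R$. For finite $n$, the function $\phi$ is replaced by $\Pi_n\phi$ and the last term of (9) appears. On the range of $\Pi_n$ this changes the first derivatives of $G$ by $O(n^{-r})$ for every $r$.

We need a class of polynomials in which to expand $G$. For an index $\alpha=(k,\sigma)$ with $\sigma=\pm$, set $W_{(k,+)}=w_k$, $W_{(k,-)}=\bar w_k$ and $[\alpha]=\sigma k$. Call a homogeneous polynomial $A=\sum A_{\alpha_1\dots\alpha_q}W_{\alpha_1}\cdots W_{\alpha_q}$, or a matrix $T$, *local* if for every $m$

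$$
|A_{\alpha_1\dots\alpha_q}|\le C_m\big(1+\big|\textstyle\sum_i[\alpha_i]\big|\big)^{-m},\qquad |T_{\alpha\beta}|\le C_m\big(1+|[\alpha]-[\beta]|\big)^{-m}.
$$

Convolutions of rapidly decreasing sequences decrease rapidly. Locality is therefore preserved by products, by brackets, and by substituting $TW$ for $W$ in any slot. It is also preserved by $\{Q,\cdot\}$, which multiplies each coefficient by $i\sum_i[\alpha_i]$. Young's inequality gives, for local $A$ of degree $q\ge2$,

$$
|A(w)|\le C\|w\|^2|w|_1^{q-2},\qquad\|\nabla A(w)\|\le C\|w\|\,|w|_1^{q-2}. \tag{11}
$$

Allowing in addition a fixed power of $\max|k_i|$ in the coefficient bounds gives a larger class that contains $Q$ and $\sum k^2|w_k|^2$. The sums defining brackets still converge absolutely there, so the Jacobi and Leibniz identities hold coefficient by coefficient.

Give $w$ weight one and $p$ weight two. Let $\mathcal P_q$ be the span of the terms $p^jA(w)$ with $A$ local of degree $q-2j\ge0$. Then $\{\mathcal P_q,\mathcal P_{q'}\}\subset\mathcal P_{q+q'-2}$.

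The Taylor coefficients of $\int F(|z|^2)$ at $\phi$ are Fourier coefficients of smooth functions, evaluated at the total wave number. With (9), this gives the expansion

$$
h=H(\phi)+h_2(w)+h_3+h_4+\cdots,\qquad h_q\in\mathcal P_q\quad(q\ge3).
$$

There are no terms linear in $w$ or in $p$ alone, because $\phi$ is a minimizer. The quadratic term is

$$
h_2=\sum(k^2+\lambda)|w_k|^2-\int(f+\phi^2f')|w|^2-\operatorname{Re}\int\phi^2f'w^2+\cdots, \tag{12}
$$

where $f,f'$ are evaluated at $\phi^2$ and the dots stand for finitely many products of two local linear forms.

To identify the frequencies of $h_2$, let $u+iv$ be the first variation of $z$ at $p=0$. Then $h_2=(\mathcal L_+u,u)+(\mathcal L_-v,v)$. This variation ranges over the elements of $Y=\{u\perp\phi,\ v\perp\phi_x\}$ whose Fourier coefficients $0$ and $1$ are real. They form a complement in $Y$ of $\operatorname{span}\{i\phi,\phi_x\}$, which is null in $Y$ for both the symplectic form and the Hessian. Another complement is $X+iX$. Hence $h_2\asymp\|w\|_{H^1}^2$, its normal modes are complete, and in canonical mode amplitudes $h_2=\sum_{j<\infty}\omega_j|\beta_j|^2$.

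It is convenient to work on one space for all $n$. For finite $n$ we evaluate each $h_q$ at $(\Pi_nw,p)$ and add $\sum_{|k|>n}(k^2+\omega_\infty)|w_k|^2$ to $h_2$. This does not affect the motion in the range of $\Pi_n$, and $h_2$ remains positive.

Let $h_{\le r}=h_2+\dots+h_r$. By Taylor's formula and (10), the remainder of $G$ after weight $r$ has $w$-gradient $O(\varepsilon^{r/2})$ and $p$-derivative $O(\varepsilon^{(r-1)/2})$. The latter enters $\dot w_k$ multiplied by $kw_k$, which is bounded in $\ell^2$. The exact motion therefore satisfies

$$
\big\|\dot w-\{w,h_{\le r}\}\big\|\le C_r\,d_n^{(r-1)/2}. \tag{13}
$$

## IV. Calculation and Analysis of the Adiabatic Invariant

We first construct the quasiparticle number of the linear motion. The flow of $h_2$ is $U_n(t)=e^{-it(D+B_n)}$, where $D$ is diagonal with entries $\sigma(k^2+\omega_\infty)$ and $B_n=\Pi_nB\Pi_n$. By (12), $B$ is local and its diagonal entries tend to zero. The Dyson series shows that $U_n(t)$ is local, uniformly for $|t|\le2\pi$, and converges strongly to $U_\infty(t)$.

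Consider the period map $M_n=U_n(2\pi)$. The free period map $M^0=e^{-2\pi iD}$ has only the eigenvalues $e^{\mp2\pi i\omega_\infty}$. To compare the two, let $e_\alpha=\sigma k^2$, and set $S_{\alpha\beta}=B_{\alpha\beta}/(e_\beta-e_\alpha)$ if $e_\alpha\ne e_\beta$ and $S_{\alpha\beta}=0$ otherwise. Nonzero denominators have modulus at least $|k|$, so $S$ is compact. With $S_n=\Pi_nS\Pi_n$ and $\hat\sigma=\operatorname{diag}(\sigma)$,

$$
K_n:=(D+B_n)(1+S_n)-(1+S_n)D=\Pi_n\big(B^\flat+\omega_\infty[\hat\sigma,S]\big)\Pi_n+B_nS_n.
$$

Here $B^\flat$ is the part of $B$ that joins $(k,\sigma)$ to $(\pm k,\sigma)$. Its entries tend to zero, so it is compact. Thus $K_\infty$ is compact, and $S_n\to S$ and $K_n\to K_\infty$ in norm. Duhamel's formula gives

$$
M_n-M^0=S_nM^0-M_nS_n-i\int_0^{2\pi}U_n(2\pi-t)K_ne^{-itD}dt.
$$

Strong convergence becomes norm convergence after multiplication on the right by a compact operator. We conclude that

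$$
M_\infty-M^0\ \text{is compact},\qquad\|M_n-M_\infty\|\to0. \tag{14}
$$

Put $\zeta_j=e^{-2\pi i\omega_j}$ and $\Sigma=\{\zeta_j^{\pm1}:1\le j\le\infty\}$. The unit eigenvectors of $D+B$ with eigenvalues $\omega_j$ tend weakly to zero, because these eigenvalues tend to infinity. Positivity of $h_2$ puts more than half of their squared norm in the components $\sigma=+$. Applying $M_\infty-M^0$ to them gives $\zeta_j\to\zeta_\infty$.

By (14), any spectral point of $M_\infty$ other than $\zeta_\infty^{\pm1}$ is an eigenvalue of finite multiplicity. Its eigenspace is invariant under $U_\infty(t)$ and so contains a normal mode. The spectrum of $M_\infty$ is therefore the compact set $\Sigma$.

The selection rule (8) shows that $\kappa(\zeta_j^{\pm1})=\pm\kappa_j$ is a well-defined function on $\Sigma$, and that for $\chi_1,\dots,\chi_q\in\Sigma$

$$
\kappa(\chi_1)+\dots+\kappa(\chi_q)\ne0\quad\Longrightarrow\quad\chi_1\cdots\chi_q\ne1. \tag{15}
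$$

Since $\zeta_j\to\zeta_\infty$ and $\kappa_j=\kappa_\infty$ for large $j$, the level sets $\Sigma_a=\{\kappa=a\}$ are compact, and there are finitely many. Extend $\kappa$ as a constant to small disjoint neighborhoods of them. For large $n$ these neighborhoods contain the spectrum of $M_n$. Let $R_a$ be the corresponding Riesz projections, and put $Z=\sum_a aR_a$.

These matrices are local. Indeed, a matrix $T$ is local exactly when $y\mapsto(e^{iy([\alpha]-[\beta])}T_{\alpha\beta})$ is infinitely differentiable in operator norm, and this property passes to bounded inverses. By (14), $(\chi-M_n)^{-1}$ is therefore local, uniformly for large $n$ and for $\chi$ in any compact set disjoint from $\Sigma$.

The quasiparticle number is the following sum over the normal modes of $h_2$:

$$
J(w)=\sum_{\rm modes}\kappa(e^{-2\pi i\omega})\,|\beta|^2.
$$

It commutes with $h_2$ and generates the flow $e^{-itZ}$, so it is a local quadratic form. For $n=\infty$ it equals $\sum\kappa_j|\beta_j|^2\ge0$, and its Hessian is invertible on $\ell^2$ because $Z$ is. By (14), $Z$ converges in norm as $n\to\infty$. Hence, uniformly for large $n$,

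$$
J(w)\asymp\|w\|^2. \tag{16}
$$

We next remove the interactions that change $J$. Say that $A$ has *charge* $a$ if $\{A,J\}=-iaA$. Inserting $1=\sum R_a$ in each slot splits a local polynomial into finitely many local pieces of the form $A(R_{a_1}W,\dots,R_{a_q}W)$. Such a piece has charge $a_1+\dots+a_q$.

Suppose that this charge is nonzero. By (15) and compactness, $|\chi_1\cdots\chi_q-1|$ is bounded below on a product of small neighborhoods of $\Sigma_{a_1},\dots,\Sigma_{a_q}$. This is why no small divisor appears. Take contours around the $\Sigma_{a_i}$ inside these neighborhoods, and take $n$ large enough that they enclose the corresponding parts of the spectrum of $M_n$. With $T_i=U_n(t)(\chi_i-M_n)^{-1}$, define

$$
A^\sharp(W)=\int_0^{2\pi}dt\oint\!\cdots\!\oint\frac{A(T_1W,\dots,T_qW)}{\chi_1\cdots\chi_q-1}\prod_{i=1}^q\frac{d\chi_i}{2\pi i}.
$$

This polynomial is local, uniformly in $n$. Evaluate the underlying multilinear form on eigenvectors of $D+B_n$ in the ranges of the $R_{a_i}$, with eigenvalues summing to $\Omega$. The integrals multiply $A$ by

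$$
\frac{\int_0^{2\pi}e^{-it\Omega}dt}{e^{-2\pi i\Omega}-1}=\frac1{-i\Omega},
$$

and on other eigenvectors they give zero. The eigenvectors span a dense subspace of $H^1$, so

$$
\{A^\sharp,h_2\}=A(R_{a_1}W,\dots,R_{a_q}W). \tag{17}
$$

The variable $p$, which describes the recoil of the soliton, needs separate attention because it has no definite charge. Let $\hat Q$ be the part of $Q$ of charge zero. The other parts of $Q$ are multiples of the corresponding parts of the local polynomial $\{Q,J\}$, so $Q-\hat Q$ is local. We may therefore use $\hat p=P-\hat Q$ instead of $p$ in the definition of $\mathcal P_q$.

Since $Q$ commutes with $\sum k^2|w_k|^2$, the bracket $\{Q,h_2\}$ is local. Its part of charge zero is $-\{\hat p,h_2\}$. For local $A$ of nonzero charge, (17) gives

$$
\{\hat p^{\,j}A^\sharp,h_2\}=\hat p^{\,j}A+j\,\hat p^{\,j-1}\{\hat p,h_2\}A^\sharp.
$$

The last term has the same weight and charge as $\hat p^{\,j}A$, and a lower power of $\hat p$. By induction on $j$, every element of $\mathcal P_q$ is the sum of a term of charge zero and a term $\{\Gamma,h_2\}$ with $\Gamma\in\mathcal P_q$. If the element is real, we may take $\Gamma$ real.

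Fix $r\ge4$. The Lie series $\exp\{\cdot,\Gamma_q\}$, with $\Gamma_q\in\mathcal P_q$ and $q\geq3$, preserves brackets of formal series. It leaves the terms of the Hamiltonian below weight $q$ unchanged, and subtracts $\{\Gamma_q,h_2\}$ at weight $q$. Choosing $\Gamma_3,\dots,\Gamma_r$ in turn, we obtain a composition $\mathcal T$ of Lie series such that $\mathcal Th_{\le r}$ commutes with $J$ through weight $r$.

Let $\tilde J$ be the part of $\mathcal T^{-1}J$ of weight at most $r$. It is a finite sum, so no question of convergence arises. Because $\{\mathcal T^{-1}J,h_{\le r}\}=\mathcal T^{-1}\{J,\mathcal Th_{\le r}\}$, we have

$$
\{\tilde J,h_{\le r}\}\in\mathcal P_{r+1}+\dots+\mathcal P_{2r-2}.
$$

By (10) and (11), an element of $\mathcal P_q$ is $O(\varepsilon^{q/2})$. The gradient of $\tilde J$ at fixed $P$ is bounded in $\ell^2$, by (11) and the bound on $(kw_k)$. With (13) we obtain

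$$
|d\tilde J/dt|\le C_r\,d_n^{(r-1)/2}. \tag{18}
$$

For $n=\infty$ this differentiation is legitimate for $H^1$ solutions. In a local polynomial, one factor of $k$ in $k^2w_k$ can be moved to another slot or absorbed by the coefficient, so the differentiated series converges absolutely. In $Q$, the terms of $\dot w_k$ that are imaginary multiples of $w_k$ drop out, and the rest converges by the Cauchy–Schwarz inequality.

It remains to show that $\tilde J$ controls the distance to the ground state. This requires care, because $p$ has weight two but can be as large as $\|w\|$. Define the *degree* of $p^jA$ to be $j+\deg A$. By (10) and (11), terms of degree three or more are $O(\varepsilon^{5/2})$.

All terms of the $\Gamma_q$ have degree at least two. Those of degree exactly two are $p\,\ell(w)$ in $\Gamma_3$, with $\ell$ a local linear form, and a multiple of $p^2$ in $\Gamma_4$. The bracket at fixed $p$ lowers the sum of the degrees by two, whereas the contribution of $\{p,\cdot\}$ lowers it by only one. At degree two, $\mathcal T^{-1}$ therefore acts as the flow of $-p\,\ell(w)$ with $p$ frozen. This flow is a translation, so

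$$
\tilde J=J(\tilde w)+O(\varepsilon^{5/2}),\qquad\tilde w=w+p\,e, \tag{19}
$$

where $e$ is a rapidly decreasing sequence. Moreover

$$
|Q(w)|=\Big|\sum k\bar w_k\tilde w_k-p\sum k\bar w_ke_k\Big|\le C\|\tilde w\|+C\varepsilon|p|.
$$

Since $p=P-Q$, it follows for small $\varepsilon$ that $|p|$, and then $\|w\|$, is at most $C(\|\tilde w\|+|P|)$. Conversely, $\|\tilde w\|+|P|\le C\varepsilon$ because $|Q|\le C\|w\|$. By (16) and (19), $\tilde J+P^2\asymp\varepsilon^2$.

Given a positive integer $\gamma$, take $r=4\gamma+5$ and set $I=\tilde J+P^2+n^{-2}$. Recalling (10) and (18), we have proved that there is $\delta>0$ such that

$$
I\asymp d_n^2,\qquad|dI/dt|\le C\,I^{1+\gamma}\qquad\text{whenever }d_n\le\delta. \tag{20}
$$

The constants and $\delta$ depend only on $f,L,N^0,H^0$ and $\gamma$. The requirement that $n$ be large is contained in $d_n\le\delta$.

## V. Relaxation Times

We can now prove (5). A solution with $d_n=0$ at one time is a ground state at all times, and there is nothing to prove. Otherwise, (20) says that $I^{-\gamma}$ has bounded time derivative while $d_n\le\delta$.

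Take $t>0$; negative times are treated in the same way. If $d_n(\psi(t))\ge\delta$, then (5) holds with any $c\le\delta$. If not, let $t_0$ be the last earlier time at which $d_n=\delta$, or $t_0=0$ if there is none. Integration from $t_0$ to $t$ gives

$$
d_n(\psi(t))^{-2\gamma}\le C\big(d_n(\psi(0))^{-2\gamma}+\delta^{-2\gamma}+t\big).
$$

Choosing $\gamma\ge1/(2\eta)$ proves (5). We needed no information about the motion outside the region $d_n\le\delta$, so the modulational instability and the merging of solitons may proceed in any manner.

Consider first the truncated system. In the equilibrium ensemble of [3,4], the mean field minimizes the truncated Hamiltonian, and the fluctuations have mean square $L^2$ norm $O(1/n)$. The energy of the mean field exceeds $H(\phi)$ by less than any power of $1/n$, as the normalized trial function $\Pi_n\phi$ shows. By the nondegeneracy (G), its distance $d$ is equally small. Markov's inequality then gives $d\le n^{-1/4}$ with probability tending to one.

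A solution must thus enter the set $\{d\le n^{-1/4}\}$ before it can resemble a typical equilibrium state. Let $t_n$ be the first time it does so. Consider data with $N=N^0$, $H\le H^0$ and $d\ge d_0>0$, such as the slightly perturbed uniform states of [4]. For large $n$, (5) gives $2n^{-1/4}\ge c(1+t_n)^{-\eta}$. Since $\eta$ is arbitrary,

$$
t_n/n^m\to\infty\qquad\text{for every }m, \tag{21}
$$

uniformly over these data. The same holds with any negative power of $n$ in place of $n^{-1/4}$.

For the full equation, (5) shows that every solution with $N=N^0$ other than a ground state satisfies

$$
t^\eta\,d(\psi(t))\to\infty\quad\text{as }t\to\infty,\qquad\text{for every }\eta>0. \tag{22}
$$

Suppose that, for an ensemble of data as above, the fluctuations about a ground state obey the equipartition bound

$$
\langle|\delta\psi_k|^2\rangle\le\frac{C}{k_{\max}(t)\,(1+k^2)}.
$$

Summing over $k$ gives $\langle d^2\rangle\le C/k_{\max}(t)$. By (5), $k_{\max}(t)$ must then grow more slowly than every power of $t$. Equipartition behind a front is therefore incompatible with algebraic motion of that front. In particular, neither law in (4) holds asymptotically, whatever exponents are substituted for $1/4$ and $4$.

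Finally, we may apply (5) both from $0$ to $t$ and from $t$ to $0$. This gives

$$
c\,d_n(\psi(0))\le d_n(\psi(t))\le c^{-1}d_n(\psi(0))\qquad\text{if }\ 1+|t|<\big(c/d_n(\psi(0))\big)^{1/\eta}, \tag{23}
$$

where we have taken $c\le1$. The ground state is thus orbitally stable in $L^2$ for arbitrarily long polynomial times, under perturbations of any bounded energy. The classical variational argument [17] requires the excess energy to be small.

## VI. Discussion and Conclusion

For all but countably many lengths $L>L_0$, we have reached three conclusions:

1. Near the ground state, a dressed number of quasiparticles is conserved to all orders, uniformly in the spectral cutoff.
2. The full NLS equation cannot drain its fluctuations into the soliton at any algebraic rate.
3. The truncated equation needs longer than any power of $n$ to reach the statistical equilibrium of [3,4] from data away from the ground state.

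The mechanism depends on the finite size of the box. To approach equilibrium, the radiation must hand its particles to the soliton while keeping its energy, and this requires interactions that change the number of quasiparticles. In a box the frequencies of short waves accumulate at a single point modulo $(2\pi/L)^2$. At each order, all such interactions are then detuned by an amount that does not shrink as the wave numbers grow.

These are asymptotic statements, and our constants are not explicit. They do not conflict with the simulations of [4]. For $f=|\psi|$, our expansion requires the fluctuations to be smaller than the minimum of $\phi$, which is tiny in a long box. The $t^{1/4}$ front may well describe an intermediate regime. What we have shown is that this regime must end.

We have not determined whether $d(\psi(t))$ tends to zero at all for typical data, or what the true equilibration time is. Nor does (5) bound the higher Sobolev norms measured in [4], since a small fraction of the particles could travel to high wave numbers while the rest stay behind. The exceptional lengths, Dirichlet boundary conditions and higher dimensions also remain open.
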